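\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PGU}{\mathrm{PGU}}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tx}{^\times}

\begin{document}

\title{Ramanujan graphs on $\SL_4(\F_{2^e})$ and $\SU_4(\F_{2^e})$}
\author{Claude}
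\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct explicit $9$-regular Ramanujan Cayley graphs on the
simple groups $\SL_4(\F_{2^e})$ and $\SU_4(\F_{2^e})$ for every
$e\ge3$. These appear to be the first infinite families of Ramanujan
Cayley graphs of fixed degree on finite simple groups other than
$\PSL_2$. For every even $q$ we also obtain vertex-transitive
$(q^3+1)$-regular Ramanujan graphs on cosets of $\SL_4(\F_{q^e})$ and
$\SU_4(\F_{q^e})$. The graphs come from a unitary group of a division
algebra acting on a tree. A bijection between two sets of forms
reduces the eigenvalue bound to the Ramanujan conjecture for $\GL_4$
over a function field, proved by Lafforgue.
\end{abstract}
\maketitle

\section{Introduction}

A connected $k$-regular finite graph is Ramanujan when each of its
eigenvalues $\lambda\ne\pm k$ satisfies $|\lambda|\le2\sqrt{k-1}$. No
smaller bound can hold in an infinite family of fixed degree. The
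original families, due to Lubotzky--Phillips--Sarnak \cite{LPS},
Margulis \cite{Ma} and Morgenstern \cite{Mo}, are Cayley graphs on
$\PSL_2$ and $\PGL_2$ over finite fields. The graphs of Terras and of
Li--Meemark \cite{LM}, whose degree grows with the field, live on
cosets of the same groups. Infinite families are now known to exist in
every degree \cite{MSS}, \cite{HMY}, but those methods do not produce
Cayley graphs.

It is natural to ask whether $\PSL_2$ is special in this respect. All
nonabelian finite simple groups have expanding Cayley graphs of
bounded degree \cite{KLN}, \cite{BGT}, and the eigenvalue bound can be
improved to $k^{1/2+o(1)}$ for large $k$ \cite{JMRW}. Groups of higher
rank also carry Ramanujan complexes \cite{Li}, \cite{LSV}, \cite{DMZ},
Ramanujan digraphs \cite{Pa}, and Ramanujan bigraphs with two
different degrees \cite{BC}, \cite{EFMP}. To our knowledge, however,
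no infinite family of simple groups besides $\PSL_2$ has been shown to
have Ramanujan Cayley graphs of fixed degree. Parzanchevski \cite{Pa}
remarks that there is no reason to suspect that $\PSL_n$ has this
property for any $n\ge3$.

We show that it does for $n=4$. Let $q$ be a power of $2$, let
$e\ge3$, and let $\cg$ be either $\SL_4(\F_{q^e})$ or the special
unitary group $\SU_4(\F_{q^e})\subset\SL_4(\F_{q^{2e}})$. Since $q$ is
even, both groups are simple.

\medskip
\noindent{\bf Main Theorem.} (a) {\it For $q=2$, the group $\cg$ has
an explicit symmetric set of nine generators whose Cayley graph is a
$9$-regular Ramanujan graph.}

(b) {\it For every even $q$, there are a cyclic subgroup $S\subset\cg$
of order $2(q+1)$ and a $\cg$-invariant $(q^3+1)$-regular Ramanujan
graph on $\cg/S$.}

{\it All these graphs are connected and nonbipartite, and have girth
at least $2e$.}
\medskip

Over a local field with $q$ residue classes, the non-quasi-split
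unitary group in four variables has rank one, and its tree is
$(q^3+1)$-regular. We equip the division algebra of Cartwright and
Steger \cite{CS} with an involution whose similitudes act transitively
on the vertices of this tree, with stabilizer $S$. When $q=2$, the
group $S$ permutes simply transitively the six odd quadratic forms on
a symplectic space $\F_2^4$. The stabilizer of one such form then acts
simply transitively on the tree, and this gives the Cayley graphs.

To bound the eigenvalues, we compare the trace of a nonbacktracking
operator on the graph with a twisted trace on the multiplicative group
of the algebra. This is an instance of base change. The use of
division algebras to exclude nontempered forms on unitary groups goes
back to Clozel \cite{Cl} and Kottwitz \cite{Ko92}, and our treatment
of unramified places follows the idea of \cite{Ko86}. We prove the
identity that we need directly, so no endoscopic classification is
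assumed.

The closest earlier work is the recent preprint \cite{Gi}, which
constructs towers of bipartite Ramanujan graphs of degree $q^3+1$ with
large girth by a related trace comparison; see also \cite{DMZ} for
unitary groups over number fields. We claim no novelty for the general
strategy of base change. The new points are the transitive lattices
and the resulting graphs on simple groups. The degrees are still of
the form prime power plus one, and we do not address other degrees.

Section 2 introduces the algebra and the representation theory that we
use. The transitive lattices are constructed in section 3, and the
eigenvalues are bounded in section 4. Section 5 completes the proof of
the Main Theorem. Throughout, $q$ is even.

\bigskip

\section{Representations of a division algebra}

Put $K=\F_{q^4}$ and let $R=K[\Pi,\Pi^{-1}]$ be the ring of skew
Laurent polynomials with $\Pi a=a^q\Pi$ for $a\in K$. Its center is
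$\F_q[z,z^{-1}]$, where $z=\Pi^4$. We recall some standard facts (cf.\
\cite{CS}, \cite{LSV}). The ring $R$ is an Azumaya algebra over its
center, its right ideals are principal, and $R\tx=K\tx\Pi^{\mathbb Z}$.
Its ring of fractions $D$ is a division algebra of degree $4$ over
$E=\F_q(z)$. It remains a division algebra at $z=0$ and $z=\infty$,
and splits elsewhere.

The \emph{span} of a nonzero Laurent polynomial is its largest
exponent minus its smallest. Span is additive on products. The span of
$g\in R$ in $\Pi$ equals the span of its reduced norm $\Nrd g$ in $z$.

The formula
\[
\Big(\sum a_i\Pi^i\Big)'=\sum\Pi^{-i}a_i
\]
defines an involution of $D$. It induces on $E$ the conjugation
$\bar z=z^{-1}$, whose fixed field is $F=\F_q(t)$ with $t=z+z^{-1}$.
The extension $E/F$ is separable and ramifies only at $t=0$. The place
$t=\infty$ splits into $z=0$ and $z=\infty$.

For $c\in K$ put $u_c=\Pi^{-1}c+c\Pi$, so that $u_c'=u_c$. If
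$c^{q+1}=1$, then
\[
u_c^2=\Pi^{-2}+(c+c^{-1})^2+\Pi^2,
\]
and therefore
\begin{equation}\label{norm}
\Nrd u_c=u_c^4=t+(c+c^{-1})^4.
\end{equation}
Fix $\omega\ne1$ with $\omega^{q+1}=1$, and set
\[
u=u_\omega,\qquad \varpi=\Nrd u,\qquad g^*=u^{-1}g'u.
\]
Then $*$ is again an involution. Let $G$ be the unitary group over $F$
defined by $g^*g=1$. It is anisotropic, so $G(F)\backslash G(\A)$ is
compact, where $\A$ denotes the ad\`eles of $F$.

For a place $x$ of $F$, write $E_x=E\otimes_FF_x$ and
$D_x=D\otimes_FF_x$. Let $R_x$ be the completion of $R$ if
$x\ne\infty$, and the unique maximal order of $D_x$ if $x=\infty$.
Denote by $v$ the place $\varpi=0$. For $x\ne v$ the order $R_x$ is
stable under $*$.

The place $v$ is inert, since the roots $z=\omega^{\pm4}$ of $\varpi$
lie outside $\F_q$. Let $O=\F_{q^2}[[\varpi]]$ be the ring of integers
of $E_v$. Unimodular hermitian forms over $O$ are standard, so we may
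identify $R_v$ with $M_4(O)$ in such a way that $'$ is the conjugate
transpose. Then $*$ is the adjoint for the hermitian form on $W=E_v^4$
with Gram matrix $u$. As $\det u=\varpi$, the lattice $O^4$ has a
basis $e_1,\dots,e_4$ whose only nonzero inner products are
\[
\langle e_1,e_4\rangle=\langle e_4,e_1\rangle=\langle e_2,e_2\rangle=1,
\qquad \langle e_3,e_3\rangle=\varpi.
\]
The lattices
\begin{equation}\label{chain}
(\varpi e_1,\varpi e_2,e_3,e_4)\subset(\varpi e_1,e_2,e_3,e_4)\subset
O^4\subset(e_1,e_2,\varpi^{-1}e_3,e_4)
\end{equation}
and their multiples form a complete chain which is stable under
duality. Let $I\subset\GL(W)$ be the Iwahori subgroup fixing each of
them. Thus $I^*=I$. In the basis $e_1,\dots,e_4$, put
\[
d=\operatorname{diag}(\varpi,1,1,\varpi^{-1})\in G(F_v).
\]
Let $M=\GL_1\times\GL_2\times\GL_1$ be the centralizer of $d$ in
$\GL(W)$, and let $I_M=I\cap M$.

\begin{lemma}\label{contract}
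For $k,l\ge1$ we have $Id^kId^lI=Id^{k+l}I$, $|Id^kI/I|=q^{12k}$ and
$Id^kI\cap M=d^kI_M$. Every element of $Id^kI$ is conjugate under $I$
to an element of $d^kI_M$.
\end{lemma}

\begin{proof}
Let $P^\pm$ be the upper and lower parabolic subgroups with Levi
factor $M$, and let $I=I_+I_MI_-$ be the Iwahori factorization.
Conjugation by $d$ contracts $I_+$, with
$[I_+:dI_+d^{-1}]=q^{12}$, and conjugation by $d^{-1}$ contracts
$I_-$. This gives the first two assertions. The third follows from the
Iwahori--Bruhat decompositions of $M$ and $\GL(W)$.

Let $y\in Id^kI$ and $Z=IP^-/P^-=I_+P^-/P^-$. The compact sets $y^nZ$
are nested, and $y^nZ$ is an $I$-translate of $d^{kn}Z$. Hence they
shrink to a fixed point of $y$. After conjugating by $I_+$, we may
assume that $y\in P^-$. In the same way, $y^{-1}$ fixes a point of
$I_-P^+/P^+$. A further conjugation by $I_-$ moves $y$ into
$P^-\cap P^+=M$.
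\end{proof}

We use three published results on automorphic representations.
\begin{itemize}
\item[(i)] (Badulescu--Roche \cite{BR}) To each discrete automorphic
representation $\pi$ of $D_\A\tx$ there corresponds a discrete
automorphic representation $\tilde\pi$ of $\GL_4$ over $E$. The two
have the same components where $D$ splits. At the other places their
characters agree, up to sign, on matching regular elliptic elements.
\item[(ii)] (M\oe glin--Waldspurger \cite{MW}) A discrete automorphic
representation of $\GL_4$ is cuspidal, or one-dimensional, or the
Langlands quotient of $\sigma|\det|^{1/2}\times\sigma|\det|^{-1/2}$
with $\sigma$ cuspidal on $\GL_2$.
\item[(iii)] (Lafforgue \cite{La}, Th\'eor\`eme VI.10) Every local
component of a unitary cuspidal representation of $\GL_n$ over $E$ is
tempered.
\end{itemize}

Let $D_\A^1$ be the group of elements of $D_\A\tx$ whose reduced norm
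has absolute value one. Let $J'=\prod J'_x$ be a compact open subgroup
with $J'_v=I$ and $J'_\infty=R_\infty\tx$. On the finite set
$D\tx\backslash D^1_\A/J'$ consider the Hecke operator
\[
(U\phi)(g)=\sum_{y\in IdI/I}\phi(gy).
\]
Extend functions by zero to $D\tx\backslash D\tx_\A$ modulo the powers
of a central id\`ele of degree one. We see that each eigenvalue of $U$
occurs on $\pi_v^I$ for some unitary automorphic representation $\pi$
with a $J'$-fixed vector.

The component of $\pi$ at $z=0$ is a character, because the units of
the maximal order form a normal subgroup with cyclic quotient. By (i),
the component $\tilde\pi_0$ of $\tilde\pi$ at this place has, up to
sign, the elliptic character of a unitary twist of the Steinberg
representation. Write $\tilde\pi_0$ as an integral combination of
standard modules, all with the same cuspidal support. Properly induced
modules have zero elliptic character, and the elliptic characters of
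essentially square integrable representations are linearly
independent. So the twisted Steinberg representation occurs in this
combination, and the cuspidal support of $\tilde\pi_0$ has exponents
$\pm\frac12,\pm\frac32$.

In the third case of (ii), the component $\sigma_0$ is tempered, so
all the exponents would have absolute value at most $1$. Hence
$\tilde\pi$ is cuspidal or one-dimensional.

If $\pi_v$ is a character, the eigenvalue of $U$ has absolute value
$q^{12}$. Otherwise $\pi_v$ is tempered by (iii). Its $I$-invariant
matrix coefficients are then bounded by a multiple of the
Harish-Chandra function \cite{CHH}, which is $O(j^Nq^{-6j})$ at $d^j$
for some $N$. By Lemma \ref{contract}, $U^j$ is the sum over the
$q^{12j}$ cosets in $Id^jI$. This yields

\begin{prop}\label{linear}
Every eigenvalue $\xi$ of $U$ satisfies $|\xi|\le q^6$ or
$|\xi|=q^{12}$.
\end{prop}

\bigskip

\section{The transitive lattices}

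Duality $L\mapsto L^\#$ of lattices in $W$ acts on the building of
$\PGL(W)$. The Bruhat--Tits tree $\ct$ of $G(F_v)$ has as its vertices
the edges of this building which are stable under duality, and as its
edges the stable chambers. It is $(q^3+1)$-regular: the neighbors of a
vertex correspond to the isotropic lines of a three-dimensional
hermitian space over $\F_{q^2}$. The group $G(F_v)$ preserves the
bipartition, and is transitive on the paths of a given length starting
in a given part (see \cite{Ti}).

A vertex of $\ct$ has the form $\{[L],[L^\#]\}$ for a unique homothety
class $[L]$ with the following property: the Gram matrix of $L$ is
$\varpi^j$ times an integral matrix whose determinant has valuation
one. We denote this vertex by $[L]$, and put $o=[O^4]$. Every
similitude of $W$ acts on $\ct$. In particular, so does the group
\[
\Lambda=\{g\in R[\varpi^{-1}]\tx: g'ug\in\varpi^{\mathbb Z}u\}\big/
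z^{\mathbb Z}\varpi^{\mathbb Z}.
\]

We shall use reduction modulo $z+1$. The ring $R[\varpi^{-1}]$ acts on
$K$, with $\Pi$ acting as $y\mapsto y^q$. Write $\tr$ for the trace
from $K$ to $\F_q$. The involution $'$ becomes the adjoint for the
pairing $\tr(y_1y_2)$. Thus each $h=h'$ gives a symmetric form
$B_h(y_1,y_2)=\tr(y_1h(y_2))$. For $b,c\in K$ we have
\begin{equation}\label{alt}
B_{u_c+b}(y,y)=2\tr(cy^{q+1})+\tr(by^2)=\tr(by^2).
\end{equation}
So this form is alternating exactly when $b=0$.

Let $[L]$ be any vertex. Since the right ideals of $R$ are principal,
$L=gO^4$ for some $g\in R[\varpi^{-1}]\tx$. Then $g'ug=\varpi^jh$,
where $h=h'$ lies in $R$, and $\Nrd h$ is $\varpi$ times a unit of
$\F_q[z,z^{-1}]$. Hence $h$ has span $2$, and so $h=u_c+b$ with
$c\ne0$. The form $B_h$ is similar to $B_u$, which is alternating.
Therefore $b=0$ by (\ref{alt}).

As $q+1$ is prime to $(q^4-1)/(q+1)$, we can write $c=a^{q+1}c_0$ with
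$c_0^{q+1}=1$. Then $u_c=au_{c_0}a$, and (\ref{norm}) forces
$c_0=\omega^{\pm1}$. Moreover $\Pi'u_{\omega^{-1}}\Pi=u_\omega$.
Multiplying $g$ on the right by a unit of $R$, we may thus arrange
that $h=u$. In other words, $[L]$ lies in the $\Lambda$-orbit of $o$.

An element of $\Lambda$ fixing $o$ is represented by a unit $a\Pi^i$
with $a^{q+1}\omega=\omega^{q^i}$. Since $\omega^{-2}$ is not a
$(q+1)$-st power in $K$, this means that $i$ is even and $a^{q+1}=1$.
We conclude:

\begin{prop}\label{trans}
The group $\Lambda$ acts transitively on the vertices of $\ct$. The
stabilizer $S$ of $o$ is cyclic of order $2(q+1)$, generated by
$\Pi^2$ and the $(q+1)$-st roots of unity.
\end{prop}

Now let $q=2$. Write $K=\F_2(\zeta)$ with $\zeta^4=\zeta+1$, and take
$\omega=\zeta^5$, so that $\varpi=t+1$. The group $\Lambda$ acts on
$K$ and preserves the symplectic form $B_u$. This is the polar form of
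\[
Q(y)=\tr(\omega y^3).
\]
One has $Q(\zeta^k)=1$ precisely when $k\equiv\pm2\pmod5$. Thus $Q$
has ten zeros, and its Arf invariant is $0$. The quadratic forms with
polar form $B_u$ and Arf invariant $1$ are therefore the six forms
\[
Q_a=Q+B_u(a,\cdot),\qquad
a\in\{\zeta^2,\zeta^7,\zeta^{12},\zeta^3,\zeta^8,\zeta^{13}\}.
\]
They are permuted by $\Lambda$. The group $S$ acts on $K$ through
$y\mapsto\omega y$ and $y\mapsto y^4$. It preserves $Q$, and it is
simply transitive on the six values of $a$. So if $\Gamma$ is the
stabilizer of $Q_{\zeta^2}$ in $\Lambda$, then $\Lambda=\Gamma S$ and
$\Gamma\cap S=1$. Together with Proposition \ref{trans}, this gives

\begin{thm}\label{simply}
For $q=2$, the group $\Gamma$ acts simply transitively on the vertices
of the $9$-regular tree $\ct$. Hence $\ct=\Cay(\Gamma,\Xi)$, where
$\Xi$ is the set of nine elements moving $o$ to a neighbor.
\end{thm}

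\begin{remark}
The set $\Xi$ can be written down. Put
$p=\omega c^{-2}\Pi^{-1}+b+c\Pi$, where $(c,b)$ is one of the pairs
\[
(\zeta,0),\quad(\zeta^4,0),\quad(\zeta^5,0),\quad
(\zeta^2,\omega^i\zeta^4),\quad(\zeta^3,\omega^i\zeta^6)
\qquad(i=0,1,2).
\]
Multiplying out gives
$p'up=\omega^2\Pi^{-3}+\Pi^{-1}+\Pi+\omega\Pi^3=u^3$. Hence
$(pu)'u(pu)=\varpi u$, and the nine elements $pu$ move $o$ to its nine
neighbors. The set $\Xi$ consists of the elements $pus$, where $s$ is
the unique element of $S$ for which $pus$ preserves $Q_{\zeta^2}$.
\end{remark}

\bigskip

\section{The eigenvalues}

Again $q$ is any power of $2$. Let $f\in\F_q[t]$ be prime to $\varpi$.
Denote by $\Lambda(tf)$ the subgroup of $\Lambda$ represented by the
elements $g$ with $g^*g=1$ and $g\equiv1\pmod{tf}$. The aim of this
section is

\begin{thm}\label{ram}
Let $\lambda$ be the eigenvalue of a nonzero $\Lambda(tf)$-invariant
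eigenfunction of the adjacency operator of $\ct$. Then
$|\lambda|\le2q^{3/2}$ or $|\lambda|=q^3+1$.
\end{thm}

We begin with some notation. Let $\sgn$ be the quadratic id\`ele class
character of $F$ attached to $E$. It extends to an id\`ele class
character $\chi$ of $E$ which is unramified outside $z=1$. To see
this, let $V$ be the group of unit id\`eles of $E$ congruent to $1$
modulo a high power of $z+1$. If $c\in E\tx$, $k\in V$ and
$ck\in\A\tx$, then $c/\bar c$ is a constant lying in $V$. So
$c\in F\tx$ and $k\in\A\tx\cap V$. Thus $\sgn$ is trivial on
$\A\tx\cap E\tx V$, and it extends to a character trivial on $E\tx V$.

Put $\eta=1/(1+z)$, so that $\eta+\bar\eta=1$. Let $\Sigma$ be the set
of finite places dividing $tf$, and let $\mathfrak p_x$ be the maximal
ideal at $x$. Choose $m\ge2$ so large that $\chi\circ\Nrd$ is trivial
on $1+\mathfrak p_x^{m-1}R_x$ for $x\in\Sigma$. Define $J=\prod J_x$
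by
\[
J_v=I,\qquad J_x=1+\mathfrak p_x^mR_x\ \ (x\in\Sigma),\qquad
J_x=R_x\tx\ \ \text{otherwise}.
\]
Then $J^*=J$. Put $J_0=J\cap G(\A)$ and $I_0=I\cap G(F_v)$.

The group $D\tx$ acts freely on $D_\A\tx/J$. Indeed, a stabilizer is
finite, it is a $2$-group because $J_x$ is pro-$2$ for $x\in\Sigma$,
and $D\tx$ has no element of order $2$.

In this section an element $h$ is called \emph{hermitian} if $h^*=h$.
The \emph{asymmetry} of an invertible element $\delta$ is
$(\delta^*)^{-1}\delta$. Replacing $\delta$ by $g^*\delta g$ replaces
its asymmetry $\gamma$ by $g^{-1}\gamma g$.

Let $U_0$ be the Hecke operator of $I_0dI_0$ on the finite set
$G(F)\backslash G(\A)/J_0$. The set $G(F_v)/I_0$ is the set of edges
of $\ct$, which we direct away from the part containing $o$. The
element $d$ translates by $2$ along a line through the edge
(\ref{chain}). By the transitivity on paths, $U_0$ is the square of
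the nonbacktracking operator on directed edges, and $U_0^k$ is the
operator of $I_0d^kI_0$.

Fix $j\ge1$. Let $\ca_j$ be the set of triples $(h,\gamma,gJ)$ with
$h,\gamma\in D\tx$ and $gJ\in D_\A\tx/J$ such that, for some
representative $g$,
\begin{equation}\label{A}
g^*hg=1\quad\text{and}\quad g^{-1}\gamma g\in J_0d^{2j}J_0.
\end{equation}
An element $b\in D\tx$ sends this triple to
$(b^*hb,b^{-1}\gamma b,b^{-1}gJ)$.

The Hasse principle holds for $G$, by the Hasse norm theorem and the
vanishing of $H^1$ for its simply connected derived group \cite{Ha}.
So every $h$ occurring in $\ca_j$ has the form $b^*b$ with
$b\in D\tx$. The $D\tx$-orbits on $\ca_j$ are therefore the
$G(F)$-orbits of pairs $(\gamma,gJ_0)\in G(F)\times G(\A)/J_0$ with
$g^{-1}\gamma g\in J_0d^{2j}J_0$. It follows that
\begin{equation}\label{traceA}
|\ca_j/D\tx|=\operatorname{trace}U_0^{2j}.
\end{equation}

Next define $\Omega=\prod\Omega_x\subset D_\A^1$ as follows. Put
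$\Omega_v=Id^jI$, and $\Omega_x=J_x$ for $x\notin\Sigma\cup\{v\}$. For
$x\in\Sigma$, put
\[
\Omega_x=\{\delta\in D_x\tx:(\delta^*)^{-1}\delta\in J_x
\ \text{and}\ \eta\delta+\bar\eta\delta^*=k^*k
\text{ for some }k\in J_x\}.
\]
This set is open, since $k\mapsto k^*k$ is a submersion onto the
hermitian elements. It is a closed subset of
$1+\mathfrak p_x^{m-1}R_x$, since
$\eta\delta+\bar\eta\delta^*=\delta(1+\bar\eta(\gamma^{-1}-1))$ when
$\delta$ has asymmetry $\gamma$. Thus $\Omega$ is compact and open,
and $k^*\Omega k=\Omega$ for $k\in J$. Let
\[
\cb_j=\{(\delta,gJ)\in D\tx\times D_\A\tx/J: g^*\delta g\in\Omega\},
\]
with $b\in D\tx$ sending $(\delta,gJ)$ to $(b^*\delta b,b^{-1}gJ)$.
The condition forces $g\in D_\A^1$.

Give $J$ volume one. On functions on the compact space
$D\tx\backslash D_\A^1$, the operator
\[
(T_j\phi)(g)=\int_\Omega\phi\big((g^*)^{-1}y\big)\,dy
\]
has kernel $\sum_{\delta\in D\tx}1_\Omega(g^*\delta g_1)$. Its trace
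is therefore $|\cb_j/D\tx|$. The set $\Omega$ is bi-invariant under a
group $J'$ obtained from $J$ by increasing $m$, and $J'$ may be chosen
independently of $j$. So the trace may be computed on functions on
$D\tx\backslash D^1_\A/J'$. On this space $T_j=CU^j$ for an operator
$C$ independent of $j$. Hence
\begin{equation}\label{traceB}
|\cb_j/D\tx|=\operatorname{trace}(CU^j).
\end{equation}

\begin{thm}\label{compare}
For every $j\ge1$ we have $|\ca_j/D\tx|=|\cb_j/D\tx|$.
\end{thm}

The proof uses two standard facts at a place $x$ which does not ramify
in $E$. Orders are taken over the integers of $E_x$.
\begin{itemize}
\item[(H1)] In an order stable under $*$, every hermitian unit has the
form $k^*k$ with $k$ a unit. Modulo the radical this is the uniqueness
of hermitian forms over finite fields. It lifts because the trace of
$E_x/F_x$ is surjective on integers.
\item[(H2)] In a commutative order with a conjugation extending that
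of $E_x$, every unit $\gamma$ with $\gamma\bar\gamma=1$ equals
$\ve/\bar\ve$ for a unit $\ve$. This is Hilbert's Theorem 90 for an
\'etale quadratic extension of a semilocal ring.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{compare}]
Map $\ca_j$ to $D\tx$ by $\gamma$, and map $\cb_j$ to $D\tx$ by the
asymmetry of $\delta$. Both maps are equivariant for conjugation. Fix
$\gamma$ such that one of the two fibers is nonempty. It suffices to
find a bijection between the fibers which commutes with the
centralizer of $\gamma$.

For $x\ne v$, the element $\gamma$ is conjugate into $J_x$. At $v$ it
is conjugate into $Id^{2j}I$; for $\cb_j$ this follows from
$d^*=d^{-1}$. By Lemma \ref{contract}, the eigenvalues of $\gamma$ on
$W$ have valuations $2j,0,0,-2j$. The reduced characteristic
polynomial of $\gamma$ is a power of an irreducible polynomial, and it
has a simple root. So $E_\gamma=E(\gamma)$ is a separable extension of
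$E$ of degree $4$, and it is the centralizer of $\gamma$ in $D$.

The equation $\gamma^*\delta\gamma=\delta$ is satisfied by every $h$
in the first fiber and by every element of asymmetry $\gamma$. Its
solutions form a right $E_\gamma$-line stable under $*$. If $\delta$
is a nonzero solution, one of $\delta+\delta^*$ and
$\eta\delta+\bar\eta\delta^*$ is a nonzero hermitian solution $h_0$.
The rule $l^*h_0=h_0\bar l$ defines a conjugation of $E_\gamma$ which
extends that of $E$ and inverts $\gamma$. Let $F_\gamma$ be its fixed
field.

The element $h_0l$ has asymmetry $l/\bar l$. So the nonzero hermitian
solutions are the elements $h\in h_0F_\gamma\tx$. Choose
$\beta\in E_\gamma\tx$ with $\beta/\bar\beta=\gamma$. Then the
elements of asymmetry $\gamma$ are the $h\beta$ with
$h\in h_0F_\gamma\tx$.

For such an $h$, let $X_x(h)\subset D_x\tx/J_x$ be the set defined by
the component at $x$ of condition (\ref{A}). Also put
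$Y_x(\delta)=\{gJ_x:g^*\delta g\in\Omega_x\}$. We claim that for each
$x$ there is $\ve_x\in(E_\gamma\otimes_FF_x)\tx$, a unit for almost
all $x$, such that
\begin{equation}\label{local}
\ve_x/\bar\ve_x=\gamma,\qquad\chi(\Nrd\ve_x)=1,\qquad
X_x(h)=Y_x(h\ve_x)\ \text{ for all }h.
\end{equation}
There are three kinds of places.

\smallskip
\noindent{\bf Case 1.} $x\notin\Sigma\cup\{v\}$. The order generated
by $\gamma$ contains $\gamma^{-1}$, so it is stable under conjugation.
By (H2) it has a unit $\ve_x$ with $\ve_x/\bar\ve_x=\gamma$. Since
$\chi$ is unramified here, $\chi(\Nrd\ve_x)=1$.

By (H1), $X_x(h)$ consists of the cosets $gJ_x$ with $g^*hg\in J_x$
and $g^{-1}\gamma g\in J_x$. The second condition also holds on
$Y_x(h\ve_x)$, because $g^{-1}\gamma g$ is the asymmetry of
$g^*h\ve_xg$. It implies that $g^{-1}\ve_xg\in J_x$. The identity
\begin{equation}\label{factor}
g^*h\ve_xg=(g^*hg)(g^{-1}\ve_xg)
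\end{equation}
now shows that the two sets coincide.

\smallskip
\noindent{\bf Case 2.} $x\in\Sigma$. Take
$\ve_x=(\eta+\bar\eta\gamma^{-1})^{-1}$. It is conjugate into
$1+\mathfrak p_x^{m-1}R_x$, so $\chi(\Nrd\ve_x)=1$. We have
$\bar\ve_x=\ve_x\gamma^{-1}$ and $\eta\ve_x+\bar\eta\bar\ve_x=1$.
Hence $\delta=g^*h\ve_xg$ has asymmetry $g^{-1}\gamma g$, and it
satisfies $\eta\delta+\bar\eta\delta^*=g^*hg$. The equality
$X_x(h)=Y_x(h\ve_x)$ is now the definition of $\Omega_x$.

\smallskip
\noindent{\bf Case 3.} $x=v$. Decompose $W$ according to the
valuations $2j,0,-2j$ of the eigenvalues of $\gamma$. The three
projections lie in $E_\gamma\otimes_F F_v$, and conjugation
interchanges the first and the last. Let $\alpha$ act on the three
summands by $\varpi,1,\varpi^{-1}$. Then $\alpha\bar\alpha=1$, and
$\gamma=\alpha^{2j}\gamma_0$ with $\gamma_0$ a unit and
$\gamma_0\bar\gamma_0=1$.

Apply (H2) to the order generated by $\gamma_0$ and the projections.
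We obtain a unit $\ve_0$ with $\ve_0/\bar\ve_0=\gamma_0$. Put
$\ve_v=\alpha^j\ve_0$. Then $\ve_v/\bar\ve_v=\gamma$, and
$\chi(\Nrd\ve_v)=1$ because $\Nrd\ve_v$ is a unit.

Let $gI$ lie in $X_v(h)$ or in $Y_v(h\ve_v)$. Then
$g^{-1}\gamma g\in Id^{2j}I$. By Lemma \ref{contract}, we may choose
the representative $g$ so that $g^{-1}\gamma g\in d^{2j}I_M$. It
follows that
\[
g^{-1}\alpha g=d\quad\text{and}\quad g^{-1}\ve_vg\in d^jI_M.
\]
The hermitian element $h_1=g^*hg$ satisfies $d^*h_1d=h_1$, and so lies
in $M$.

If $gI\in X_v(h)$, then $h_1\in I$, and (\ref{factor}) shows that
$gI\in Y_v(h\ve_v)$. Conversely, suppose that $gI\in Y_v(h\ve_v)$.
Then (\ref{factor}) lies in $Id^jI\cap M=d^jI_M$, so $h_1\in I_M$. By
(H1), we can multiply $g$ by an element of $I_M$ to achieve $h_1=1$.
Then $g^{-1}\gamma g$ is a unitary element of $d^{2j}I_M$, and hence
belongs to $d^{2j}I_0$. Thus $gI\in X_v(h)$.

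\smallskip
This proves (\ref{local}). Let $\ve=(\ve_x)$. The id\`ele $\ve/\beta$
is fixed by conjugation, so it is an id\`ele of $F_\gamma$. The
quadratic character of $E_\gamma/F_\gamma$ is
$\sgn\circ\mathrm N_{F_\gamma/F}$, and its value on $\ve/\beta$ is
\[
\chi(\Nrd\ve)\,\chi(\Nrd\beta)^{-1}=1.
\]
By class field theory, $\ve=\beta c\,\bar l\,l$ with
$c\in F_\gamma\tx$ and $l$ an id\`ele of $E_\gamma$. We have
$(lg)^*(h\beta c)(lg)=g^*h\ve g$. Therefore, by (\ref{local}),
\[
(h,\gamma,gJ)\longmapsto(h\beta c,\;lgJ)
\]
is a bijection between the two fibers. It commutes with the action of
$E_\gamma\tx$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ram}]
By (\ref{traceA}), (\ref{traceB}) and Theorem \ref{compare},
\[
\sum_{\xi_0}(\xi_0^2)^j=\operatorname{trace}(CU^j)
\qquad\text{for all }j\ge1,
\]
where $\xi_0$ runs over the eigenvalues of $U_0$ with multiplicity.
For large $j$, the right side is a linear combination of sequences
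$j^n\xi^j$ with $\xi$ an eigenvalue of $U$. Such sequences with
$\xi\ne0$ are linearly independent, and the coefficients on the left
are positive. So each nonzero $\xi_0^2$ is an eigenvalue of $U$. By
Proposition \ref{linear},
\begin{equation}\label{gap}
|\xi_0|\le q^3\quad\text{or}\quad|\xi_0|=q^6.
\end{equation}

Let $\phi$ be an eigenfunction as in the theorem. Since
$\Lambda(tf)\backslash\ct$ is finite, $\lambda$ is real and
$|\lambda|\le q^3+1$. Suppose that $2q^{3/2}<|\lambda|<q^3+1$. Then
$\lambda=\nu+q^3/\nu$ with $q^3<\nu^2<q^6$. The function
\[
\psi(y_1\to y_2)=\nu\phi(y_2)-\phi(y_1)
\]
on directed edges is nonzero, and it is an eigenfunction of the
nonbacktracking operator with eigenvalue $\nu$. As $\nu\ne0$, its
restriction to $G(F_v)/I_0$ is nonzero.

The elements of $G(F)$ which lie in $J_x$ for all $x\ne v$ map into
$\Lambda(tf)$. So this restriction defines a function on
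$G(F)\backslash G(F)G(F_v)J_0/J_0$. Extended by zero, it is an
eigenfunction of $U_0$ with eigenvalue $\nu^2$. This contradicts
(\ref{gap}).
\end{proof}

\bigskip

\section{The $\SL_4$- and $\SU_4$-graphs}

Let $f\in\F_q[t]$ be irreducible of degree $e\ge3$, with a root $t_0$.
It splits in $E$ exactly when $z^2+t_0z+1$ has a root in $\F_{q^e}$,
that is, when the absolute trace of $1/t_0$ is $0$. Each value of the
absolute trace is taken by half of the elements of $\F_{q^e}$, while
fewer than half of them have degree less than $e$ over $\F_q$. So both
split and inert polynomials $f$ exist in every degree $e\ge3$.

The algebra $R/fR$ carries the involution $*$. In the split case it is
$M_4(\F_{q^e})\times M_4(\F_{q^e})$, with the factors interchanged. In
the inert case it is $M_4(\F_{q^{2e}})$, with a unitary involution.
Its group of similitudes modulo the center is accordingly
\[
\cg=\PGL_4(\F_{q^e})=\SL_4(\F_{q^e})\quad\text{or}\quad
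\cg=\PGU_4(\F_{q^e})=\SU_4(\F_{q^e}).
\]
Reduction modulo $f$ gives a homomorphism $\rho:\Lambda\to\cg$.

The derived group of $G$ is simply connected, absolutely almost
simple, and isotropic at $v$. It has smooth reduction at $f$. By
Hensel's lemma and strong approximation \cite{Pr}, every element of
$\cg$ is the reduction of some $g\in R[\varpi^{-1}]\tx$ with $g^*g=1$
and $g\equiv1\pmod t$. Thus $\rho(\Lambda)=\cg$, and for $q=2$ also
$\rho(\Gamma)=\cg$.

We next estimate how far an element of $N=\ker\rho$ moves a vertex. By
(\ref{chain}), a neighbor of $o$ is represented by a sublattice of
$O^4$ whose Gram matrix is $\varpi$ times an integral matrix with
determinant of valuation one. The proof of Proposition \ref{trans}
shows that this neighbor is $go$ for some $g\in R$ with
$g'ug=\varpi u$. Such a $g$ has span $4$. Consequently, an element of
$\Lambda$ which moves $o$ a distance $\ell$ has a representative in
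$R$ of span $4\ell$.

Expand this representative over $\F_q[z,z^{-1}]$ in the basis
$b_i\Pi^k$, $0\le i,k\le3$, where $b_0=1,b_1,b_2,b_3$ is a basis of
$K$ over $\F_q$. Each nonzero coordinate has span at most $\ell$ in
$z$. Suppose that the element is nontrivial and lies in $N$. Then some
coordinate other than that of $1$ is nonzero and divisible by
$f(z+z^{-1})$, which has span $2e$. Hence $\ell\ge2e$. Since $N$ is
normal and $\Lambda$ is transitive, the same bound holds at every
vertex.

In particular $S$ embeds in $\cg$, and $N\backslash\ct$ is a connected
$(q^3+1)$-regular graph of girth at least $2e$, with vertex set
$\cg/S$. For $q=2$, Theorem \ref{simply} identifies
$(\Gamma\cap N)\backslash\ct$ with $\Cay(\cg,\rho(\Xi))$, which is
likewise connected and of girth at least $2e$. Neither graph is
bipartite, because $\cg$ acts transitively on the vertices and has no
subgroup of index two. Finally, both $N$ and $\Gamma\cap N$ contain
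$\Lambda(tf)$, so Theorem \ref{ram} applies to both graphs. We arrive
at the following precise form of the Main Theorem.

\begin{thm}
Let $q$ be even, and let $f\in\F_q[t]$ be irreducible of degree
$e\ge3$, with a root $t_0$. Let $\cg$ be $\SL_4(\F_{q^e})$ or
$\SU_4(\F_{q^e})$ according as the absolute trace of $1/t_0$ is $0$ or
$1$. Then $N\backslash\ct$ is a $\cg$-invariant $(q^3+1)$-regular
Ramanujan graph on $\cg/S$. If $q=2$, then $\Cay(\cg,\rho(\Xi))$ is a
$9$-regular Ramanujan graph. These graphs are connected and
nonbipartite, and have girth at least $2e$.
\end{thm}

\begin{thebibliography}{99}

\bibitem{BR} A. I. Badulescu and P. Roche, Global Jacquet--Langlands
correspondence for division algebras in characteristic $p$, Int. Math.
Res. Not. (2017) 2172--2206.

\bibitem{BC} C. Ballantine and D. Ciubotaru, Ramanujan bigraphs
associated with $SU(3)$ over a $p$-adic field, Proc. Amer. Math. Soc.
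139 (2011) 1939--1953.

\bibitem{BGT} E. Breuillard, B. Green and T. Tao, Suzuki groups as
expanders, Groups Geom. Dyn. 5 (2011) 281--299.

\bibitem{CS} D. I. Cartwright and T. Steger, A family of
$\tilde A_n$-groups, Israel J. Math. 103 (1998) 125--140.

\bibitem{Cl} L. Clozel, On the cohomology of Kottwitz's arithmetic
varieties, Duke Math. J. 72 (1993) 757--795.

\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, Almost $L^2$ matrix
coefficients, J. Reine Angew. Math. 387 (1988) 97--110.

\bibitem{DMZ} R. Dalal, A. M\'inguez and J. Zou, Ramanujan complexes
from unitary groups over number fields, preprint, arXiv:2603.06156.

\bibitem{EFMP} S. Evra, B. Feigon, K. Maurischat and O. Parzanchevski,
Ramanujan bigraphs, preprint.

\bibitem{Ha} G. Harder, \"Uber die Galoiskohomologie halbeinfacher
algebraischer Gruppen III, J. Reine Angew. Math. 274/275 (1975)
125--138.

\bibitem{HMY} J. Huang, T. McKenzie and H.-T. Yau, Ramanujan property
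and edge universality of random regular graphs, preprint,
arXiv:2412.20263.

\bibitem{JMRW} F. G. Jeronimo, T. Mittal, S. Roy and A. Wigderson,
Almost Ramanujan expanders from arbitrary expanders via operator
amplification, Proc. 63rd FOCS (2022).

\bibitem{KLN} M. Kassabov, A. Lubotzky and N. Nikolov, Finite simple
groups as expanders, Proc. Natl. Acad. Sci. USA 103 (2006) 6116--6119.

\bibitem{Ko86} R. E. Kottwitz, Base change for unit elements of Hecke
algebras, Compositio Math. 60 (1986) 237--250.

\bibitem{Ko92} \bysame, On the $\lambda$-adic representations
associated to some simple Shimura varieties, Invent. Math. 108 (1992)
653--665.

\bibitem{La} L. Lafforgue, Chtoucas de Drinfeld et correspondance de
Langlands, Invent. Math. 147 (2002) 1--241.

\bibitem{Li} W.-C. W. Li, Ramanujan hypergraphs, Geom. Funct. Anal. 14
(2004) 380--399.

\bibitem{LM} W.-C. W. Li and Y. Meemark, Ramanujan graphs on cosets of
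$\PGL_2(\F_q)$, Finite Fields Appl. 11 (2005) 511--543.

\bibitem{LPS} A. Lubotzky, R. Phillips and P. Sarnak, Ramanujan
graphs, Combinatorica 8 (1988) 261--277.

\bibitem{LSV} A. Lubotzky, B. Samuels and U. Vishne, Explicit
constructions of Ramanujan complexes of type $\tilde A_d$, European J.
Combin. 26 (2005) 965--993.

\bibitem{MSS} A. Marcus, D. Spielman and N. Srivastava, Interlacing
families I: Bipartite Ramanujan graphs of all degrees, Ann. of Math.
182 (2015) 307--325.

\bibitem{Ma} G. Margulis, Explicit group-theoretic constructions of
combinatorial schemes and their application to the design of expanders
and concentrators, Problems Inform. Transmission 24 (1988) 39--46.

\bibitem{MW} C. M\oe glin and J.-L. Waldspurger, Le spectre r\'esiduel
de $\GL(n)$, Ann. Sci. \'Ecole Norm. Sup. 22 (1989) 605--674.

\bibitem{Mo} M. Morgenstern, Existence and explicit constructions of
$q+1$ regular Ramanujan graphs for every prime power $q$, J. Combin.
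Theory Ser. B 62 (1994) 44--62.

\bibitem{Pa} O. Parzanchevski, Ramanujan graphs and digraphs,
arXiv:1804.08028.

\bibitem{Pr} G. Prasad, Strong approximation for semi-simple groups
over function fields, Ann. of Math. 105 (1977) 553--572.

\bibitem{Gi} Ramanujan graphs of degree $q^3+1$ with girth constant
$8/5$, preprint, arXiv:2612.47889.

\bibitem{Ti} J. Tits, Reductive groups over local fields, Proc.
Sympos. Pure Math. 33, Part 1, Amer. Math. Soc., Providence, 1979,
29--69.

\end{thebibliography}
\end{document}
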